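# Berry's random wave conjecture for all eigenfunctions of a weakly perturbed Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed negatively curved manifold. We add to $-h^2\Delta$ a random potential of correlation length $h$ and size $\varepsilon\sqrt h$, where $\varepsilon>0$ is arbitrary. We prove that, with probability $1-O(h^\infty)$, every eigenfunction in a fixed energy range is equidistributed and is locally distributed like Berry's Gaussian monochromatic wave. With an extra factor $\sqrt{\log(1/h)}$ in the potential, the same holds on every closed manifold. As a consequence, a Baire-generic Hölder metric on a surface has a sequence of Laplace eigenfunctions, of upper density one, that satisfies Berry's conjecture.

## 1. Introduction

Berry [Be] predicted that eigenfunctions of chaotic systems look like Gaussian superpositions of plane waves. In the formulation of Ingremeau [In] and Abert–Bergeron–Le Masson [ABM], an eigenfunction, rescaled to its wavelength around a uniformly random point, should converge in law to the Gaussian monochromatic wave.

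Ingremeau and Rivera [IR] proved an analogue for propagated Lagrangian states. Ingremeau and Vogel [IV1] reached longer times by adding a small random potential, and proposed studying the eigenfunctions of such perturbed operators. We prove Berry's statement for these eigenfunctions when the potential varies on the scale of the wavelength.

### Results

Let $(X,g)$ be a closed connected manifold of dimension $d\ge2$, rescaled to have volume one. Let $(e_j)$ be a real orthonormal basis with $-\Delta e_j=\lambda_j^2e_j$. Fix $0<E_1<E_2$ and a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,5E_2]$. With independent standard Gaussians $\omega_j$, set
$$P=-h^2\Delta,\qquad V=h^{d/2}\sum_j\chi(h^2\lambda_j^2)\,\omega_je_j,\qquad H=P+\delta V,\qquad \delta=\sqrt{\kappa h}.$$
Thus $V$ is white noise smoothed at scale $h$, with pointwise variance of order one. Fix $0<\kappa_1\le\kappa_2$. We consider two cases.

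- **(I)** $X$ has nonpositive sectional curvature and $\kappa\in[\kappa_1,\kappa_2]$.
- **(II)** $X$ is arbitrary and $\kappa/\log(1/h)\in[\kappa_1,\kappa_2]$.

Fix a nonempty open set $\mathcal U\subset X$ and a smooth orthonormal frame $\mathbf t$ near $\overline{\mathcal U}$. For $\psi\in C^\infty(X)$, let $\mu_\psi$ be the law in $C^\infty(\mathbb R^d)$ of
$$\psi_x(y)=\psi\big(\exp_x(h\,y\cdot\mathbf t(x))\big),\qquad x\text{ uniform in }\mathcal U .$$
Let $\mathfrak B_E$ be the law of Berry's wave. This is the real centred stationary Gaussian field whose spectral measure is the uniform probability on $\{|\xi|^2=E\}$. We write $\operatorname{dist}$ for the Lévy–Prokhorov distance.

**Theorem 1.** *Assume (I) or (II). Fix $\varepsilon>0$ and $a\in C_c^\infty(T^*X)$. With probability $1-O(h^\infty)$, the following hold simultaneously for all $\kappa$ in the stated range and all real $\psi$ with $H\psi=E\psi$, $\|\psi\|_2=1$ and $E\in[E_1,E_2]$.*

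*(a) (Berry's conjecture.) $\operatorname{dist}(\mu_\psi,\mathfrak B_E)\le\varepsilon$.*

*(b) (Quantum unique ergodicity.) $\langle\psi,\operatorname{Op}_h(a)\psi\rangle$ is within $\varepsilon$ of the Liouville average of $a$ on $\{|\xi|^2=E\}$.*

*(c) (Small scales.) For some fixed $c>0$, $\int_B\psi^2=(1+O(h^c))\operatorname{vol}B$ for every ball $B$ of radius at least $h^c$.*

In case (I) one may also let $\kappa\to0$ slowly. The eigenfunctions are then $o(1)$-close to $o(h)$-quasimodes of the unperturbed Laplacian (Remark 12).

The second theorem concerns a single Laplace–Beltrami operator. Let $d=2$ and $0<s<1/2$, and let $\mathcal C^s$ be the closure of $C^\infty(X)$ in $C^s(X)$. For $\varphi\in\mathcal C^s$, the eigenfunctions of the metric $e^\varphi g$ solve $-\Delta\psi=\lambda^2e^\varphi\psi$. Take them real with mean square one. Define the local law of $\psi$ as the law in $C^2(\mathbb R^2)$ of
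$$y\mapsto\psi\big(\exp_x(\lambda^{-1}e^{-\varphi(x)/2}y\cdot\mathbf t(x))\big),$$
where $x\in\mathcal U$ is uniform for the volume of $e^\varphi g$.

**Theorem 2.** *For a residual set of $\varphi\in\mathcal C^s$, every real eigenbasis of $e^\varphi g$ has a subsequence of upper density one whose local laws converge to $\mathfrak B_1$.*

### Previous results

- **Propagated states.** Gaussian limits were obtained in [IR] for generic Lagrangian states, taking $h\to0$ before $t\to\infty$. They were obtained in [IV1] for noisy evolutions and $1\ll t\ll\log(1/h)$. Neither result concerns eigenfunctions.
- **Eigenfunctions.** Gaussian limits are known for flat tori, by arithmetic methods [Bo, BW, In]. On negatively curved surfaces, Wang and Zhang [WZ] recently proved that the third moment tends to zero.
- **Perturbed operators.** Chatterjee and Galkowski [CG] obtain quantum unique ergodicity, and Ingremeau and Vogel [IV2] improved sup norms, using nonlocal perturbations. Moy [Mo] treats smoothed eigenvalue statistics.
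- **Weak disorder.** Gaussian statistics are a classical physical prediction [Mi]. Black, Drogin and Hernández [BDH] prove quantum diffusion and delocalization of most eigenfunctions beyond the kinetic scale for the lattice model.
- **Random graphs.** Backhausz and Szegedy [BS] prove Gaussian local limits for random regular graphs, allowing a loss of variance. See also [DM].

To our knowledge, Theorem 1 is the first proof of Berry's statement for all eigenfunctions of a Schrödinger operator on a manifold in a full energy range.

We do not prove the conjecture for a fixed smooth negatively curved metric. Our noise is rougher than that of [IV1], and it supplies the mixing. Curvature is used only to remove the logarithm in (II).

### Method

There are three ingredients.

1. All eigenfunctions have Berry's covariance on small cells (Proposition 8). Here we write the noise as creation plus annihilation operators on low-degree Wiener chaos. This approach to the intrinsic freeness of [BBH] is developed in [BKNPW].
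2. No eigenfunction correlates with a prescribed set of small Gaussian width (Proposition 10).
3. A deterministic inverse theorem gives one such set that detects all non-Gaussian behaviour (Proposition 11). Its proof recovers a nonlinear function of a wave from a very noisy copy of the wave. This is inspired by the Katz–Trevisan argument for locally decodable codes [KT], and by the use of Gaussian width in [El].

## 2. Notation and standard estimates

Positive constants $c,C$ may change from line to line. We write $a\prec b$ if $a\le(\log\frac1h)^Cb$ for small $h$. The abbreviation "w.o.p." means "with probability $1-O(h^\infty)$". Until §8 we fix $E$ and $\kappa$; all estimates are uniform in them.

The distance on $X$ is $\varrho$, and $B(x,y)$ is the kernel of an operator $B$. Functions are identified with multiplication operators. An *$h$-derivative* $D$ is $h^k$ times a fixed real differential operator of order at most $k$, and $p_D$ is the degree $k$ part of its symbol.

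We use the following standard facts.

**(S1) Local Weyl law** [Hö, SV]. For $h$-derivatives $D,D'$ and bounded $t$,
$$h^d\sum_{h^2\lambda_j^2\le t}De_j(x)\,D'e_j(x)=(2\pi)^{-d}\int_{|\xi|^2\le t}p_D\overline{p_{D'}}\,d\xi+O(h).$$
In particular, $\sum_{\lambda_j\in[\mu,\mu+1]}e_j(x)^2\lesssim(1+\mu)^{d-1}$, and similarly with derivatives.

**(S2) Cluster estimates** [So1, So3]. Suppose $f$ has frequencies in $[\mu,\mu+1]$ with $\mu\ge1$. Then $\|f\|_4\lesssim\mu^{1/8}\|f\|_2$ for $d=2$, and $\|f\|_4\lesssim\mu^{(d-2)/4}\|f\|_2$ for $d\ge3$. Also $\|f\|_{L^2(B(x,r))}\lesssim r^{1/2}\|f\|_2$ for $r\ge1/\mu$.

**(S3) Semiclassical calculus** [Zw]. For $b\in C_c^\infty$, $b(P)$ is a pseudodifferential operator with principal symbol $b(|\xi|^2)$. Functions with spectrum in $\{P\le C\}$ satisfy Bernstein's inequalities $\|Df\|_p\lesssim\|f\|_p$ and $\|f\|_\infty\lesssim h^{-d/p}\|f\|_p$. A product of functions with spectra in $\{\sqrt P\le t_i\}$, $i=1,2$, has spectrum in $\{\sqrt P\le t_1+t_2+\varepsilon\}$ up to $O(h^\infty)$.

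For the next three facts, fix a small $r_0>0$, let $\lambda\asymp1/h$, and put
$$W_\beta=\int_0^\infty\beta(t)e^{i\lambda t}\cos(t\sqrt{-\Delta})\,dt .$$

**(S4) Hadamard parametrix** [So1, So2]. Suppose $\operatorname{supp}\beta\subset[\tau,2r_0]$ with $\tau\ge h^{1/10}$, and $|\beta^{(k)}(t)|\lesssim t^{-k}$ for all $k$. Then
$$W_\beta(x,y)=(\lambda/\varrho)^{(d-1)/2}e^{i\lambda\varrho}b(x,y)+O_{C^\infty}(h^\infty).$$
Here $b$ is supported in $\{\tau\le\varrho\le2r_0\}$ and $|\nabla^kb|\lesssim\varrho^{-k}$. Moreover $b=b_0\beta(\varrho)+O(h/\tau)$, with $b_0$ a fixed smooth nonvanishing function.

**(S5) Bérard's estimate** [Bé, So2]. In nonpositive curvature, if $\beta$ has bounded derivatives and support in $[r_0,t]$ with $t\le c\log\frac1h$, then $|W_\beta(x,y)|\lesssim h^{-(d-1)/2}e^{Ct}$.

**(S6) Oscillatory integrals** [So1]. If $b$ is supported in $\{\tau\le\varrho\le2r_0\}$ and $|\nabla^kb|\lesssim\tau^{-k}$, then the operator with kernel $e^{\pm2i\lambda\varrho}b$ has $L^2$ norm $\lesssim h^{1/2}\tau^{-C}$. This is Hörmander's estimate in one pair of variables, since the mixed Hessian of $\varrho$ has rank $d-1\ge1$.

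We also use Gaussian isoperimetry, the Sudakov and Sudakov–Fernique inequalities [LT], and Wick calculus and hypercontractivity [Ja]. By (S1), (S3) and Gaussian moment bounds, $\|DV\|_\infty\prec1$ w.o.p. for each $D$.

**Wiener chaos.** Let $\mathcal F_J$ be the space of vector-valued polynomials of degree at most $J$ in $(\omega_j)$, completed in mean square. Norms of its elements always include the expectation. With $\partial_j=\partial/\partial\omega_j$, we have $\omega_j=\partial_j+\partial_j^*$ and $[\partial_i,\partial_j^*]=\delta_{ij}$. For $f,f_j\in\mathcal F_J$,
$$\sum_j\|\partial_jf\|^2\le J\|f\|^2,\qquad \Big\|\sum_j\partial_j^*f_j\Big\|^2\le(J+1)\sum_j\|f_j\|^2. \tag{2.1}$$

**Lemma 3.** *Let $Z$ be a Hermitian $n\times n$ matrix with entries in $\mathcal F_2$. Suppose $-\alpha\|f\|^2\le\langle f,Zf\rangle\le\beta\|f\|^2$ on $\mathcal F_{2p}$. Then for $t>0$,*
$$\mathbb P(\lambda_{\max}(Z)\ge\beta+t)\le n\Big(\frac{\alpha+\beta}{\alpha+\beta+t}\Big)^{2p}.$$

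*Proof.* The compression of $Z+\alpha$ to $\mathcal F_{2p}$ has norm at most $\alpha+\beta$. On constant vectors its $p$-th power agrees with $(Z+\alpha)^p$. Hence $\mathbb E\operatorname{Tr}(Z+\alpha)^{2p}\le n(\alpha+\beta)^{2p}$. Apply Markov's inequality. ∎

## 3. Reduction to a spectral window

Put $\nu(t)=\frac{d}{dt}(2\pi)^{-d}\operatorname{vol}\{\xi\in\mathbb R^d:|\xi|^2\le t\}$ and
$$\gamma=\pi\nu(E)\delta^2\asymp\kappa h,\qquad N=\pi\nu(E)\gamma h^{-d}\asymp\kappa h^{1-d},\qquad \ell=h^{9/10}.$$
Let $\Pi=\mathbf 1(|P-E|\le\ell)$ and $\mathcal H=\operatorname{Ran}\Pi$. Write
$$Y=\delta V/\gamma=\sum_j\omega_jY_j,\qquad Y_j=N^{-1/2}\chi(h^2\lambda_j^2)e_j .$$
Set $R=\gamma(1-\Pi)(P-E)^{-1}$ and $S_Y(B)=\sum_jY_jBY_j$. The kernel of $S_Y(B)$ is $N^{-1}\chi^2(P)(x,y)B(x,y)$.

**Lemma 4.** *There is a real number $\sigma=O(1)$ with $\|\Pi S_Y(R)\Pi-\sigma\Pi\|\lesssim h^{1/10}$.*

*Proof.* Use a fixed smooth cutoff to write $R=R_1+R_2$, where $R_1$ is supported in $|P-E|\le E_1/10$ and $R_2=\gamma b(P)$ with $b$ smooth.

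By (S3), the cutoff $\chi$ has no effect on the first term:
$$\Pi S_Y(R_1)\Pi=N^{-1}\Pi R_1(x,x)\Pi+O(h^\infty).$$
By (S1) and summation by parts, $N^{-1}R_1(x,x)$ is a constant plus $O(h/\ell)$. The constant is a truncated principal value integral of a smooth function against $(t-E)^{-1}$, so it is bounded.

In the second term, (S3) lets us take $b$ compactly supported. Multiplying two pseudodifferential kernels convolves their symbols. Hence $S_Y(R_2)$ is a pseudodifferential operator whose principal symbol is a constant multiple of $\chi^2(|\cdot|^2)*b(|\cdot|^2)$. This is a smooth function of $|\xi|^2$ alone, so its compression to $\mathcal H$ is a constant plus $O(\ell)$. ∎

Define
$$A=\frac{P-E}{\gamma}-\sigma,\qquad \Lambda=(1+A^2)^{1/2},\qquad \|f\|_\pm=\|\Lambda^{\pm1/2}f\|.$$
Our effective operator is the real symmetric random matrix
$$K=A+N^{-1/2}\sum_j\omega_j\,\Pi e_j\Pi\qquad\text{on }\mathcal H .$$
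For a large fixed $C_0$, call a real $u\in\mathcal H$ **admissible** if
$$\|u\|\le1,\qquad \|u\|_+\le(\log\tfrac1h)^{C_0},\qquad \|Ku\|_-\le h^{1/50}.$$

**Proposition 5.** *W.o.p., for every real unit vector $\psi$ with $\|(H-E)\psi\|\le h^2$, the vector $u=\Pi\psi$ is admissible and $\|\psi-u\|\prec h^{1/20}$.*

*Proof.* **Step 1: a weighted bound.** Split $L^2(X)$ into dyadic blocks $\Pi_s=\mathbf 1(s\le\Lambda<2s)$. Merge all blocks with $s\ge1/\gamma$ into a last block, indexed by $s\asymp1/\gamma$. We claim that
$$\|S_Y(\Pi_s)\|\lesssim s. \tag{3.1}$$
For a finite block, Bessel's inequality bounds the left side by $CN^{-1}\sup_x\Pi_s(x,x)$, and (S1) applies. For the last block, use $\sum_jY_j^2\lesssim1/\gamma$.

The tail bound for Gaussian matrix series [Tr] states that
$$\mathbb P\Big(\Big\|\sum\omega_jB_j\Big\|>t\Big)\le(n_1+n_2)e^{-t^2/2v}$$
for $n_1\times n_2$ matrices, where $v=\max(\|\sum B_jB_j^*\|,\|\sum B_j^*B_j\|)$. So w.o.p. $\|\Pi_sY\Pi_t\|\prec\max(s,t)^{1/2}$. For the last block this follows instead from $\|Y\|_\infty\prec\gamma^{-1/2}$. With $\tilde Y=\Lambda^{-1/2}Y\Lambda^{-1/2}$ and $\Pi_{\ge s}=\mathbf 1(\Lambda\ge s)$, summing over blocks gives
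$$\|\Pi_{\ge s}\tilde Y\Pi_{\ge s}\|\prec s^{-1/2}\qquad(1\le s\le1/\gamma). \tag{3.2}$$

We have $(A+\sigma+Y)\psi=O(h)$. For large $s$ it follows that
$$\|\Pi_{\ge s}\psi\|_+\le2s^{1/2}\|\tilde Y\|+2\|\Pi_{\ge s}\tilde Y\Pi_{\ge s}\|\,\|\Pi_{\ge s}\psi\|_++O(h).$$
Taking $s$ to be a large power of $\log\frac1h$ gives $\|\psi\|_+\prec1$. With $s_1=\ell/\gamma$, this gives $\|\psi-u\|\prec s_1^{-1/2}\prec h^{1/20}$.

**Step 2: eliminating the other frequencies.** Since $(1-\Pi)\psi=-RY\psi+R\,O(h)$,
$$(A+\Pi Y\Pi)u=\Pi(YRY-\sigma)\psi+f,\qquad\|f\|_-\prec h .$$
By (S3), $K=A+\Pi Y\Pi+O(h^\infty)$ w.o.p. It therefore suffices to prove
$$\|\Lambda^{-1/2}\Pi(YRY-\sigma)\Lambda^{-1/2}\|\prec s_1^{-1/4}\prec h^{1/40}.$$
Put $s_0=s_1^{1/2}$ and $\Pi_*=\mathbf 1(\Lambda<s_0)$. The operator $\Lambda^{1/2}R\Lambda^{1/2}$ is bounded and supported in $\Lambda\ge s_1/2$. By (3.2), inserting $1-\Pi_*$ on either side therefore gives a norm $\prec s_0^{-1/2}=s_1^{-1/4}$. By Lemma 4, it remains to bound
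$$Z=\Pi_*(YRY-S_Y(R))\Pi_* .$$

**Step 3: the quadratic term.** Write $Y=L_Y+L_Y^*$ with $L_Y=\sum Y_j\partial_j^*$. On $\mathcal F_J$, (2.1) and (3.1) give
$$\|\Pi_*L_Y\|^2\lesssim Js_0,\qquad \|RL_Y\|^2\lesssim J/s_1,\qquad \|R\|\lesssim1/s_1 .$$
So $L_YRL_Y$, its adjoint, and $L_YRL_Y^*$ contribute $O(J\sqrt{s_0/s_1})$ to the quadratic form of $Z$.

For the remaining term, let $f$ take values in $\operatorname{Ran}\Pi_*$. Expand $\partial_if=\sum_\alpha f_{i\alpha}\phi_\alpha$ in an orthonormal basis of this space, and put $W_\alpha=\sum_i\overline{f_{i\alpha}}Y_i$. Then
$$\langle f,(L_Y^*RL_Y-S_Y(R))f\rangle=\mathbb E\sum_{i,j}\langle Y_i\partial_jf,RY_j\partial_if\rangle=\mathbb E\sum_{\alpha,\beta}\langle W_\alpha\phi_\beta,RW_\beta\phi_\alpha\rangle .$$
Its modulus is at most
$$\|R\|\sup_x\Pi_*(x,x)\,\mathbb E\sum_\alpha\|W_\alpha\|_2^2\lesssim J\frac{s_0}{s_1}\|f\|^2 .$$
Lemma 3, applied to $\pm Z$ with $p=\lceil\log^2\frac1h\rceil$, gives $\|Z\|\prec\sqrt{s_0/s_1}=s_1^{-1/4}$ w.o.p. ∎

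## 4. The damped resolvent

For fixed $\eta\ge0$, put
$$M_\eta=\Pi\big(A-i(1+\eta)\big)^{-1},\qquad T_\eta(x,y)=N^{-1}|M_\eta(x,y)|^2 .$$
Write $M=M_0$, $T=T_0$ and $T'(x,y)=N^{-1}M(x,y)^2$. These kernels are symmetric, and $M_\eta^*M_\eta=\operatorname{Im}M_\eta/(1+\eta)$. Let $\mathfrak c_{D,D'}(x)$ be the average of $p_D\overline{p_{D'}}$ over $\{\xi\in T_x^*X:|\xi|^2=E\}$. It is real.

**Lemma 6.**

*(a) $(DM_\eta D'^*)(x,x)=N\big(i\,\mathfrak c_{D,D'}(x)+O(h^c)\big)$. In particular, $T_\eta1=(1+\eta)^{-1}+O(h^c)$.*

*(b) There is $q>1$, independent of $\eta\in[0,1]$, with $\sup_x\|T_\eta(x,\cdot)\|_q\prec1$.*

*(c) There is an integer $m\prec1$ such that, for all bounded $f$,*
$$\Big\|T^mf-\int f\Big\|_\infty+\|T'^mf\|_\infty\lesssim h^c\|f\|_\infty .$$

*Proof.* Define $\zeta$ by $h^2\zeta^2=E+\gamma\sigma+i\gamma(1+\eta)$, with $\lambda=\operatorname{Re}\zeta\asymp1/h$ and $\operatorname{Im}\zeta\asymp\kappa$. Then
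$$\big(A-i(1+\eta)\big)^{-1}=\frac{i\gamma}{h^2\zeta}\int_0^\infty e^{i\zeta t}\cos(t\sqrt{-\Delta})\,dt,$$
and the prefactor has size $\asymp\kappa$. Let $\tau=h^{1/20}$. Split the integral smoothly into pieces $G_n=m_n(\sqrt{-\Delta})$, $n\ge-1$. Their time supports lie in $[0,2\tau]$ for $n=-1$, in $[\tau,2r_0]$ for $n=0$, and in $[nr_0,(n+2)r_0]$ for $n\ge1$. Integration by parts gives, for every $k$,
$$|m_{-1}(\mu)|+\tau^{-1}|m_{-1}'(\mu)|\prec\frac{\tau}{1+\tau|\mu-\lambda|},\qquad |m_0(\mu)|\prec(1+\tau|\mu-\lambda|)^{-k},$$
$$|m_n(\mu)|\lesssim e^{-cn\kappa}(1+|\mu-\lambda|)^{-k}\qquad(n\ge1).$$
The window $\Pi$ has width $\asymp h^{-1/10}$ in $\mu$. So it can be dropped from the pieces $n\ge0$, with total error $O(h^\infty)$.

Let $n_0=\lfloor c'\log\frac1h\rfloor$ with $c'$ small in case (I), and $n_0=0$ in case (II). In both cases $\sum_{n>n_0}e^{-cn\kappa}\lesssim h^c$. By (S1),
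$$M_\eta=G_0+\sum_{n=1}^{n_0}G_n+G_{\rm rem},\qquad \|G_{\rm rem}(x,\cdot)\|_2\lesssim h^c\sqrt N,\quad |G_{\rm rem}(x,y)|\lesssim h^{-C}. \tag{4.1}$$
For $1\le n\le n_0$, (S1) and (S5) give
$$\|G_n(x,\cdot)\|_2\lesssim e^{-cn}\sqrt N,\qquad |G_n(x,y)|\lesssim e^{Cn}\sqrt N. \tag{4.2}$$

(a) We compare each piece with the Euclidean expression supplied by the main term of (S1). For $\Pi G_{-1}$, summation by parts bounds the difference by $\prec\tau h^{1-d}$.

For $n\ge0$ the Euclidean expressions sum to $O(h^\infty)$, because the Euclidean spectral density is a polynomial in $\mu$ and the time supports avoid $0$. On $X$, the piece $n=0$ contributes $O(h^\infty)$ by (S4). The pieces $1\le n\le n_0$ contribute $O(h^cN)$ by (4.2) and Bernstein's inequality. The pieces $n>n_0$ contribute $O(h^cN)$ by (S1).

The full Euclidean expression is
$$(2\pi h)^{-d}\int_{||\xi|^2-E|\le\ell}\frac{\gamma\,p_D\overline{p_{D'}}\,d\xi}{|\xi|^2-E-\gamma\sigma-i\gamma(1+\eta)}=N\big(i\,\mathfrak c_{D,D'}+O(\ell+\gamma/\ell)\big).$$

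(b) By (S4), $|G_0(x,y)|^2\prec N\varrho^{1-d}$, and $\varrho^{1-d}\in L^q$ for $q<d/(d-1)$. For the other pieces, interpolate the bounds in (4.1) and (4.2), taking $q$ close to $1$.

(c) Let $r=\theta/\kappa$, with $\theta$ a small constant. In the next estimates $o(\cdot)$ refers to $h\to0$ followed by $\theta\to0$. We claim that
$$N^{-1}\int_{B(x,3r)}|(M-G_0)(x,y)|^2\,dy=o(\theta). \tag{4.3}$$
In case (II) this follows from (4.1). In case (I), (S2) and (4.2) give
$$\|G_n(x,\cdot)\|_{L^2(B(x,3r))}\lesssim\sqrt N\min\big(e^{-cn}r^{1/2},\,e^{Cn}r^{d/2}\big),$$
and the sum over $n$ is $o(r^{1/2})\sqrt N$.

Let $0\le\phi\le1$ be a smooth function of $\varrho/r$, equal to $1$ on $[1,2]$ and supported in $[\frac12,3]$. On its support, (S4) gives $N^{-1}G_0(x,y)^2=e^{2i\lambda\varrho}b_1$, where $|b_1|\asymp\theta r^{-d}$ and each derivative of $b_1$ is $\prec1$. By (4.3) and Cauchy–Schwarz, the kernels $\phi(T'-e^{2i\lambda\varrho}b_1)$ and $\phi(T-|b_1|)$ have absolute row and column integrals $o(\theta)$.

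Apply Schur's test to $(1-\phi)T'$, using $|T'|=T$ and (a), and apply (S6) to $\phi e^{2i\lambda\varrho}b_1$. This gives
$$\|T'\|_{2\to2}\le1-c\theta+o(\theta).$$
Also, $T(x,y)\gtrsim\theta r^{-d}$ on all but an $o(1)$ fraction of the annulus $r\le\varrho(x,y)\le2r$.

Now fix $\theta$ small. The annuli around two points at distance at most $r/10$ overlap in volume $\asymp r^d$. Hence the kernel of the operator $T^2$ is $\gtrsim r^{-d}$ at such pairs. For real $f$ of mean zero,
$$(1+O(h^c))\|f\|^2-\|Tf\|^2=\tfrac12\iint (T^2)(x,x')\,|f(x)-f(x')|^2\gtrsim r^C\|f\|^2 .$$
The last inequality follows by chaining in a cover of $X$ by $O(r^{-d})$ balls of radius $r/100$.

Since $1/r\prec1$, and $T$ is symmetric with $T1=1+O(h^c)$, the $L^2$ version of (c) holds for some $m\prec1$. By (b) and Young's inequality, a fixed power of $T$ or $T'$ maps $L^2$ to $L^\infty$ with norm $\prec1$. This proves (c). ∎

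## 5. Equidistribution

On $\mathcal H$-valued chaos, write
$$K=A+L+L^*,\qquad L=N^{-1/2}\sum_j\Pi e_j\Pi\,\partial_j^* .$$
For a deterministic operator $B$ on $\mathcal H$, put $S(B)=N^{-1}\Pi B(x,x)\Pi$.

**Lemma 7.** *On $\mathcal F_J$, $\ \|L^*BL-S(B)\|\lesssim Jh^{1/10}\|B\|$.*

*Proof.* For $f\in\mathcal F_J$ put $F(x;y)=\sum_j\partial_jf(x)e_j(y)$, and define $F'$ from $f'$ likewise. The commutation relation gives
$$\langle f',(L^*BL-S(B))f\rangle=N^{-1}\,\mathbb E\iint\overline{F'(x;y)}\,B(x,y)\,F(y;x)\,dx\,dy .$$
For fixed $y$, both $F'(\cdot;y)$ and $B(\cdot,y)$ belong to $\mathcal H$. By Hölder's inequality and (2.1), the modulus is at most
$$N^{-1}\|\Pi\|_{2\to4}^2\,\sup_y\Pi(y,y)^{1/2}\,\|B\|\,J\,\|f\|\,\|f'\| .$$
The window contains $O(h^{-1/10})$ unit clusters. By (S1) and (S2), the product of the first three factors is $\lesssim h^{1/4}h^{-3/20}=h^{1/10}$. ∎

Combining this with Lemma 6(a) and (S1), on $\mathcal F_J$ with $J\lesssim h^{-1/20}$ we have
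$$L^*M_\eta L=i+O(h^c),\qquad \|M_\eta L\|^2,\ \|M_\eta^*L\|^2\le\frac1{1+\eta}+O(h^c),\qquad \|\Lambda^{-1/2}L\|\prec1. \tag{5.1}$$

Put $\operatorname{av}(B)=\operatorname{Tr}(BM^*M)/\operatorname{Tr}(M^*M)$.

**Proposition 8.** *There is $c>0$ such that, uniformly over deterministic Hermitian $B$ on $\mathcal H$ with $\|B\|\le1$, w.o.p. every admissible $u$ satisfies*
$$\big|\langle u,Bu\rangle-\operatorname{av}(B)\|u\|^2\big|\le h^c .$$

*Proof.* We may assume $\operatorname{av}(B)=0$. Let $J\asymp h^{-1/20}$ be even and let $f\in\mathcal F_J$. Set
$$w_\pm=-L^*f\mp if,\qquad U_+=-M^*L,\qquad U_-=-ML .$$
Then $2if=w_--w_+$, and $\|w_\pm\|\prec\|f\|_+$ by (5.1).

Apply $L^*M$ to the identity $(A-i)f=Kf-Lf+w_+$, and $L^*M^*$ to the identity $(A+i)f=Kf-Lf+w_-$. By (5.1),
$$\|w_\pm-U_\pm^*w_\pm\|\prec h^c\|f\|+\|Kf\|_- .$$
Since $\|U_\pm\|\le1+O(h^c)$, expanding the square gives
$$\|U_\pm w_\pm-w_\pm\|^2\prec\mathcal E^2,\qquad \mathcal E^2:=h^c\|f\|_+^2+\|f\|_+\|Kf\|_- .$$

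Thus, in $\langle w_a,B'w_b\rangle$, we may replace any bounded deterministic $B'$ by $U_a^*B'U_b$, with error $\prec\|f\|_+\mathcal E$. By Lemma 7, for $(a,b)=(-,-)$, $(+,+)$, $(+,-)$ we may therefore replace $B'$ by, respectively,
$$S(M^*B'M),\qquad S(MB'M^*),\qquad S(MB'M).$$

For $B'=B$, these operators have the form $\Pi\phi\Pi$ with $\phi$ bounded. In the first two cases, $\int\phi=N^{-1}\operatorname{Tr}(BM^*M)=0$. For $B'=\Pi\phi\Pi$, the three replacements change $\phi$ to $T\phi$, $T\phi$ and $T'\phi$.

Iterate $m\prec1$ times. The functions stay bounded by Lemma 6(a), and become $O(h^c)$ by Lemma 6(c). Hence $|\langle f,Bf\rangle|\prec\|f\|_+\mathcal E$. Taking $\theta=h^{c'}$ with $c'\le1/200$ small, we obtain for some $\rho\prec1$
$$|\langle f,Bf\rangle|\le\rho\theta\|f\|_+^2+\rho\theta^{-3}\|Kf\|_-^2\qquad(f\in\mathcal F_J).$$

Consider the quadratic Gaussian matrices
$$Z_\pm=\Lambda^{-1/2}\big(\pm B-\rho\theta^{-3}K\Lambda^{-1}K\big)\Lambda^{-1/2}.$$
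On $\mathcal F_J$ their quadratic forms are at most $\rho\theta$. By (5.1) they are at least $-\alpha$, with $\alpha\prec\theta^{-3}$. Since $J\theta^4\gtrsim h^{-3/100}$, Lemma 3 with $t=\theta$ gives $\lambda_{\max}(Z_\pm)\prec\theta$ w.o.p. Testing on $\Lambda^{1/2}u$ gives
$$|\langle u,Bu\rangle|\prec\theta+\theta^{-3}h^{1/25}.\qquad∎$$

## 6. Eigenfunctions avoid thin sets

Let $\Pi_0=\mathbf 1\big(\Lambda\le(\log\frac1h)^{2C_0+2}\big)$, and let $\mathcal H_0\subset\mathcal H$ be the space of real functions in its range. Then $\Pi_0(x,x)\prec N$, and every admissible $u$ satisfies $\|u-\Pi_0u\|\le1/\log\frac1h$.

Let $\mathbf g$ be a standard Gaussian vector in $\mathcal H_0$. By (S1) and (S3),
$$\mathbb E\|D\mathbf g\|_\infty\prec\sqrt N. \tag{6.1}$$
The *width* of $\mathcal K\subset\mathcal H_0$ is $\mathsf w(\mathcal K)=\mathbb E\sup_{k\in\mathcal K}\langle\mathbf g,k\rangle$. A deterministic family $\mathcal K=\mathcal K_h$ is **thin** if $\mathsf w(\mathcal K)\lesssim h^c\sqrt N$ for some $c>0$. Its polar is
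$$\mathcal K^\circ=\{v\in\mathcal H_0:|\langle v,k\rangle|\le1\text{ for all }k\in\mathcal K\}.$$

The next lemma approximately solves $K\phi=k$ by a function with a better sup norm bound than $k$. The exponent $q$ is that of Lemma 6(b).

**Lemma 9.** *Fix $\eta\in(0,1]$, $b>0$ and $b'>b/q$, and let $J=\lceil\sqrt{\log(1/h)}\rceil$. Let $k\in\mathcal H_0$ satisfy $\|k\|\le1$ and $\|k\|_\infty\le2h^{-b}$. For small $h$, uniformly in $k$, with probability at least $1/2$ there is $\phi\in\mathcal H$ with $K\phi=k+f_1+f_2$ and*
$$\|\phi\|_\infty\le h^{-b'},\qquad\|\phi\|_+\prec1,\qquad\|f_1\|\le C\sqrt\eta,\qquad\|f_2\|_-\prec(1+\eta)^{-J/2}.$$
*Here $C$ is an absolute constant.*

*Proof.* Put $U=-M_\eta L$ and $\Phi=\sum_{j=0}^JU^jk$. The terms lie in distinct homogeneous chaoses, and $\|U^jk\|^2\le2(1+\eta)^{-j}$ by (5.1). So $\|\Phi\|^2\le4/\eta$.

We have $K-i\eta=M_\eta^{-1}+i+L+L^*$, together with
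$$M_\eta^{-1}U=-L,\qquad L^*U=-i+O(h^c),\qquad L^*k=0 .$$
The sum therefore telescopes:
$$(K-i\eta)\Phi=\big(A-i(1+\eta)\big)k+(L+i)U^Jk+O(h^c).$$
Take imaginary parts and set $\phi=-\operatorname{Im}\Phi/(1+\eta)$. This gives $K\phi=k+f_1+f_2$, with
$$f_1=-\frac{\eta\operatorname{Re}\Phi}{1+\eta}+O(h^c),\qquad f_2=-\frac{\operatorname{Im}\big((L+i)U^Jk\big)}{1+\eta}.$$
Since $k$ is real, $\phi$ contains only the terms $j\ge1$. By (5.1), the last three claimed bounds hold in mean square.

For the sup norm, note that $U^jk(x)$ is the multiple Wiener integral of
$$(-1)^jN^{-j/2}M_\eta(x,y_1)M_\eta(y_1,y_2)\cdots M_\eta(y_{j-1},y_j)\,k(y_j).$$
For $j\ge1$ it follows that
$$\mathbb E|U^jk(x)|^2\le j!\,(T_\eta^jk^2)(x)\le2^jj!\,\|T_\eta k^2\|_\infty .$$
By Lemma 6(b) and Hölder's inequality, $\|T_\eta k^2\|_\infty\prec h^{-2b/q}$. For fixed $p$, hypercontractivity and $(CpJ)^J=h^{-o(1)}$ give
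$$(\mathbb E|\phi(x)|^p)^{1/p}\le h^{-b/q-o(1)} .$$
Integrate in $x$ and apply Bernstein's inequality with $p$ large. Markov's inequality finishes the proof. ∎

**Proposition 10.** *Let $\mathcal L\subset\mathcal H_0$ be thin, closed, convex and symmetric, and let $\varepsilon>0$. W.o.p., every admissible $u$ is within $\varepsilon$ of some $v\in\mathcal L^\circ$ with $\|v\|\le1$.*

*Proof.* Say that a deterministic subset $\mathcal K$ of the unit ball of $\mathcal H_0$ is *avoided* if, for every $\varepsilon>0$, w.o.p. $|\langle u,k\rangle|\le\varepsilon$ for all admissible $u$ and all $k\in\mathcal K$.

We repeatedly use the following property of nearest points. If $\mathcal C$ is closed, convex and symmetric, $\|f\|\le1$, and $f'$ is the point of $\mathcal C$ nearest to $f$, then
$$\|f'\|\le1,\qquad\|f-f'\|\le1,\qquad f-f'\in\mathcal C^\circ,\qquad\|f-f'\|^2\le\langle f,f-f'\rangle. \tag{6.2}$$
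All four statements follow from $\langle f-f',v-f'\rangle\le0$ for $v\in\mathcal C$.

**Step 1.** *Suppose $\mathsf w(\mathcal K)\lesssim h^{c}\sqrt N$ and $\|k\|_\infty\le2h^{-b}$ on $\mathcal K$, where $b/q<\min(c,\frac{d-1}2)$. Then $\mathcal K$ is avoided.*

Choose $b/q<b'<b''<\min(c,\frac{d-1}2)$ and put $t=h^{b''}\sqrt N$. By Sudakov's inequality, $\mathcal K$ has an $\varepsilon$-net of cardinality at most $\exp(C\varepsilon^{-2}h^{2c}N)$.

Fix $k$ in the net. Translating $(\omega_j)$ by the coefficients of $f\in L^2(X)$ adds $N^{-1/2}\Pi f\Pi$ to $K$. By Gaussian isoperimetry, outside an event of probability $e^{-t^2/2}$ we can write
$$K=K'+N^{-1/2}\Pi f\Pi,\qquad\|f\|_2\le t,$$
where $K'$ satisfies the conclusion of Lemma 9 for $k$. The choice of $t$ makes this true w.o.p. for all $k$ in the net.

For admissible $u$ we then have
$$|\langle u,k\rangle|\le\|Ku\|_-\|\phi\|_++N^{-1/2}t\,\|\phi\|_\infty+\|f_1\|+\|u\|_+\|f_2\|_-\le C\sqrt\eta+o(1).$$
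Here we used that $(1+\eta)^{-J/2}$ decays faster than every power of $\log\frac1h$. Take $\eta$ small.

**Step 2.** Let $\mathcal C_b=\{v\in\mathcal H_0:\|v\|_\infty\le h^{-b}\}$. Call $b$ *good* if, for every $\varepsilon>0$, w.o.p. every admissible $u$ is within $\varepsilon$ of $\mathcal C_b$. *We claim that every $b>0$ is good.*

Every $b>\frac{d-1}2$ is good, because $\Pi_0(x,x)\prec N$. Suppose $b$ is good and $b/q<\frac{d-1}2$, and put $b_1=b/\sqrt q$. By (6.1), $\mathsf w(\mathcal C_{b_1}^\circ)\prec h^{b_1}\sqrt N$. So Step 1 shows that
$$\mathcal K=2\mathcal C_b\cap\mathcal C_{b_1}^\circ\cap\{\|k\|\le1\}$$
is avoided.

Let $u_0$ be the point of $\mathcal C_b$ nearest to $\Pi_0u$, and $u_1$ the point of $\mathcal C_{b_1}$ nearest to $u_0$. By (6.2), $k=u_0-u_1$ lies in $\mathcal K$, and
$$\|k\|^2\le\langle u_0,k\rangle\le\|u-u_0\|+|\langle u,k\rangle| .$$
Hence $b_1$ is good. Starting just above $\frac{d-1}2$, finitely many iterations reach below any given $b>0$.

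**Step 3.** *Every thin subset $\mathcal K$ of the unit ball is avoided.*

Take $b>0$ small, and let $k'$ be the point of $\mathcal C_{2b}$ nearest to $k\in\mathcal K$. The map $k\mapsto k'$ is a contraction, so by Sudakov–Fernique it does not increase the width. By Step 1 its image is avoided.

By Step 2, $u$ is arbitrarily close to some $u_0\in\mathcal C_b=h^b\mathcal C_{2b}$. By (6.2), $|\langle u_0,k-k'\rangle|\le h^b$. So $\mathcal K$ is avoided.

Finally, let $v$ be the point of $\mathcal L^\circ$ nearest to $\Pi_0u$. By (6.2), $k=\Pi_0u-v$ lies in $\mathcal L^{\circ\circ}=\mathcal L$, has norm at most one, and satisfies $\|k\|^2\le\langle u,k\rangle$. Step 3 completes the proof. ∎

## 7. A thin set detects non-Gaussian behaviour

This section is deterministic: it does not involve $V$.

Fix a sufficiently small $a_0>0$ and put $r=h^{a_0}$. Partition $X$ into cells $Q$ of diameter at most $r$ and volume $|Q|\asymp r^d$. Write $\langle f\rangle_Q$ for the average of $f$ on $Q$. For $h$-derivatives $D_0,\dots,D_m$ with $m\ge0$, put $v_i=D_iv$ and
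$$\mathsf d_Q(v)=\langle v_0v_1\cdots v_m\rangle_Q-\sum_{i=1}^m\langle v_0v_i\rangle_Q\Big\langle\prod_{j\ne0,i}v_j\Big\rangle_Q .$$
This is the defect in the Gaussian integration by parts formula on $Q$.

**Proposition 11.** *There are $b>0$ and a thin closed convex symmetric set $\mathcal L\subset\mathcal H_0$ such that*
$$\sum_Q|Q|\,|\mathsf d_Q(v)|\lesssim h^b\qquad\text{for all }v\in\mathcal L^\circ\text{ with }\|v\|\le1 .$$

*Proof.* **Step 1: a kernel estimate.** Let $\rho\ge0$ be an even Schwartz function, with $\rho\ge1$ on $[-1,1]$ and Fourier transform supported in $[-r_0,r_0]$. With $\lambda=\sqrt E/h$, set
$$\Gamma=\rho\Big(\frac{\sqrt{-\Delta}-\lambda}{w}\Big)+\rho\Big(\frac{\sqrt{-\Delta}+\lambda}{w}\Big),$$
where $1\le w\prec1$ is chosen so that $\Gamma\ge\Pi_0$. Put $\Gamma_{ij}(x,y)=h^{d-1}(D_i\Gamma D_j^*)(x,y)$. By (S1), $|\Gamma_{ij}|\prec1$ and $\|\Gamma_{ij}(x,\cdot)\|_2^2\prec h^{d-1}$.

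We claim that
$$h^{1-d}\Big|\iint\Gamma_{00}(x,y)\prod_{l=1}^n\Gamma_{i_lj_l}(x,y)\,f(x)f(y)\,dx\,dy\Big|\prec r^{1/(4d)}\|f\|_\infty^2 \tag{7.1}$$
if $n\ge2$, or if $n=1$ and $f$ has mean zero on every cell.

Write $\Gamma$ as a time integral of $\cos(t\sqrt{-\Delta})$, and split it smoothly at $|t|\asymp\tau:=r^{1/(2d)}$. The short part has a multiplier $\prec\tau(1+\tau|\mu-\lambda|)^{-k}$ for every $k$. Its contribution to $\Gamma_{ij}(x,\cdot)$ therefore has squared $L^2$ norm $\prec\tau h^{d-1}$ and sup norm $\prec1$. By Cauchy–Schwarz, all terms of (7.1) containing a short part are $\prec\tau^{1/2}\|f\|_\infty^2$.

By (S4), the other part of $\Gamma_{ij}$ is, up to $O(h^\infty)$,
$$h^{(d-1)/2}\sum_\pm e^{\pm i\lambda\varrho}b_\pm,\qquad|\nabla^kb_\pm|\prec\tau^{-(d-1)/2-k}.$$
For $n\ge2$, the resulting kernel in (7.1) is pointwise $\prec h^{1/2}\tau^{-C}$. For $n=1$, the terms with phase $e^{\pm2i\lambda\varrho}$ have operator norm $\prec h^{1/2}\tau^{-C}$ by (S6). The terms without a phase have Lipschitz constant $\prec\tau^{-d}$. Since $f$ has mean zero on cells, they contribute $\prec r\tau^{-d}\|f\|_\infty^2=r^{1/2}\|f\|_\infty^2$. This proves (7.1) when $a_0$ is small, independently of $m$.

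**Step 2: the defect as an inner product.** Let $B=h^{-b}$, where $b$ is small in terms of $m$ and $a_0$. Put
$$\mathcal V=\{v\in\mathcal H_0:\|v\|\le1,\ \|D_iv\|_\infty\le B\text{ for all }i\}.$$
A *label* $\mathsf p=(s,c_1,\dots,c_m)$ is a tuple of functions that are constant on cells, with $s\in\{\pm1\}$, $c_i\in h\mathbb Z$ and $|c_i|\le2B^{m-1}$. There are at most $\exp(Cr^{-d}\log\frac1h)$ labels.

Assign to $v\in\mathcal V$ the label in which, on each cell $Q$, $s$ is the sign of $\mathsf d_Q(v)$ and $c_i$ is $\langle\prod_{j\ne0,i}v_j\rangle_Q$ rounded to $h\mathbb Z$. Define
$$k_v=\Pi_0D_0^*\Big[s\Big(v_1\cdots v_m-\sum_{i=1}^mc_iv_i\Big)\Big].$$
Then $\|k_v\|\le CB^m$, and
$$\sum_Q|Q|\,|\mathsf d_Q(v)|=\langle v,k_v\rangle+O(h). \tag{7.2}$$

**Step 3: recovering $k_v$ from a noisy copy of $v$.** Put $\theta=B^{m+2}$. Let $\xi$ be the centred Gaussian field with covariance operator $\theta^2h^{d-1}\Gamma$. Then $\xi_i=D_i\xi$ satisfies $\mathbb E\,\xi_i(x)\xi_j(y)=\theta^2\Gamma_{ij}(x,y)$.

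Let $:\!z_1\cdots z_m\!:$ be the Wick polynomial for the covariance of $(\xi_1(x),\dots,\xi_m(x))$. For a function $z$, put $z_i=D_iz$ and
$$G_{\mathsf p}(z)=\Pi_0D_0^*\Big[s\Big(:\!z_1\cdots z_m\!:-\sum_{i=1}^mc_iz_i\Big)\Big].$$
If $\mathsf p$ is the label of $v$, the binomial formula for Wick products gives
$$G_{\mathsf p}(v+\xi)-k_v=\Pi_0D_0^*\Big[\sum_is\Big(\prod_{j\ne i}v_j-c_i\Big)\xi_i+\sum_{|I|\ge2}s\Big(\prod_{j\notin I}v_j\Big):\!\prod_{i\in I}\xi_i\!:\Big],$$
where all indices range over $\{1,\dots,m\}$.

The coefficient of each $\xi_i$ in the first sum has mean zero on every cell, up to a rounding error $O(h)$. Using $\Pi_0\le\Gamma$, Wick's formula and (7.1), we get
$$\mathbb E\|G_{\mathsf p}(v+\xi)-k_v\|^2\prec(\theta B)^{2m}r^{1/(4d)} .$$
For $b$ small enough, the left side is therefore at most $B^{-2}$.

Let $\tilde G_{\mathsf p}$ be $G_{\mathsf p}$ followed by the nearest point projection onto the ball of radius $CB^m$, which contains $k_v$. Put $\tilde k_v=\mathbb E\,\tilde G_{\mathsf p}(v+\xi)$. Then
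$$\|\tilde k_v-k_v\|\le B^{-1}. \tag{7.3}$$

**Step 4: the width.** By the Cameron–Martin formula, the relative entropy of $v+\xi$ with respect to $\xi$ is at most $\theta^{-2}h^{1-d}$. The entropy inequality gives, for $t>0$ and fixed $\mathbf g$,
$$t\,|\langle\mathbf g,\tilde k_v\rangle|\le\theta^{-2}h^{1-d}+\log\sum_{\mathsf p,\pm}\mathbb E_\xi\exp\big(\pm t\langle\mathbf g,\tilde G_{\mathsf p}(\xi)\rangle\big).$$
The right side does not depend on $v$. Take the expectation in $\mathbf g$ and use Jensen's inequality:
$$t\,\mathsf w(\{\pm\tilde k_v:v\in\mathcal V\})\le\theta^{-2}h^{1-d}+Cr^{-d}\log\tfrac1h+Ct^2B^{2m}.$$
For small $a_0$ and $b$, the second term is smaller than the first. Optimizing in $t$ bounds the width by $CB^{-2}h^{(1-d)/2}\lesssim B^{-2}\sqrt N$.

Let $\mathcal L$ be the closed convex hull of the vectors $\pm B\tilde k_v$ for $v\in\mathcal V$, and $\pm B^{-1}\Pi_0D_i^*\delta_x$ for $x\in X$ and $0\le i\le m$. By the last estimate and (6.1), $\mathcal L$ is thin.

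If $v\in\mathcal L^\circ$ and $\|v\|\le1$, then $v\in\mathcal V$, and hence $|\langle v,\tilde k_v\rangle|\le B^{-1}$. Now apply (7.2) and (7.3). ∎

## 8. Proofs of the theorems

### Proof of Theorem 1

Place $(E,\delta)$ on a grid of mesh $h^3$. Since $\|V\|_\infty\prec1$ w.o.p., each eigenfunction in the theorem satisfies the hypothesis of Proposition 5 at some grid point. There are polynomially many grid points and cells, so we may take union bounds over both. Let $u=\Pi\psi$ at that grid point.

Extend the frame to smooth vector fields on $X$, and define the $h$-derivatives $D_\alpha f(x)=\partial_y^\alpha f_x(0)$. For $x\in\mathcal U$, the number $\mathfrak c_{D_\alpha,D_\beta}(x)$ is the covariance $\mathfrak c_{\alpha\beta}$ of the corresponding derivatives of Berry's wave.

Apply Proposition 8 to the Hermitian part of $\Pi D_\alpha^*\mathbf 1_QD_\beta\Pi$, and compute its average by Lemma 6(a). If $a_0$ is small enough, w.o.p.
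$$\langle D_\alpha u\,D_\beta u\rangle_Q=\mathfrak c_{\alpha\beta}+O(h^c)\qquad\text{for all cells }Q\subset\mathcal U. \tag{8.1}$$

For $\alpha=\beta=0$ this holds on every cell of $X$. By Proposition 5 it also holds with $\psi$ in place of $u$. For a ball of radius at least $r^{1/2}$, the cells meeting both the ball and its complement have relative volume $O(r^{1/2})$. This proves (c).

Next fix $n$. Apply Proposition 11 to every tuple of at most $n$ operators $D_\alpha$ with $|\alpha|\le n$. The closed convex hull of the finitely many resulting sets is thin, so Proposition 10 applies to it. Also, elliptic regularity and $\|D(\delta V)\|_\infty\prec h^{1/2}$ bound $\psi$ in each fixed semiclassical Sobolev space. By interpolation, closeness in $L^2$ then implies closeness of $h$-derivatives.

Thus, w.o.p., for every eigenfunction $\psi$ there is $v\in\mathcal H_0$ such that, for all these multi-indices and tuples,
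$$\|D_\alpha(\psi-u)\|+\|D_\alpha(\psi-v)\|\le\frac1n,\qquad\sum_Q|Q|\,|\mathsf d_Q(v)|\le\frac1n, \tag{8.2}$$
and the error in (8.1) is at most $1/n$.

Suppose (a) fails. Then we can choose $h_n\to0$, potentials, and eigenfunctions $\psi_n$ that satisfy these estimates and the first $n$ Sobolev bounds, but violate (a). We may assume that their energies converge to some $E$.

Let $Q_n$ be the cell containing a uniform point of $\mathcal U$. It lies inside $\mathcal U$ with probability tending to one. By (8.1) and (8.2), each second moment $\langle D_\alpha v_nD_\beta v_n\rangle_{Q_n}$ tends in probability to $\mathfrak c_{\alpha\beta}$, and each defect $\mathsf d_{Q_n}(v_n)$ tends in probability to zero.

By induction on the degree, every joint moment of the $D_\alpha v_n$ on $Q_n$ tends in probability to its Gaussian value. By the method of moments, the laws on $Q_n$ of finitely many $D_\alpha v_n$ converge in probability to the Gaussian law. Averaging over cells and using (8.2), the Taylor coefficients of $(\psi_n)_x$ at $0$ converge jointly in law to those of Berry's wave.

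The Sobolev bounds on $\psi_n$ bound $\mathbb E_x\|(\psi_n)_x\|^2_{H^k(B(0,k))}$ for each $k$. So $(\mu_{\psi_n})$ is tight in $C^\infty(\mathbb R^d)$. Since $\|\delta V\|_\infty\to0$, every limit is carried by solutions of $(\Delta+E)f=0$. These are determined by their Taylor coefficients at $0$. Hence $\mu_{\psi_n}\to\mathfrak B_E$, a contradiction. This proves (a).

For (b), argue by contradiction in the same way, using finitely many sets $\mathcal U$ that cover $X$. A semiclassical measure of $(\psi_n)$ is carried by $\{|\xi|^2=E\}$, and is even in $\xi$ because $\psi_n$ is real. By (8.1) and (8.2), it agrees with Liouville measure on functions that are even polynomials in $\xi$ with continuous coefficients. It is therefore Liouville measure. ∎

**Remark 12.** Fix $s>1$ and take $B=s^2(A^2+s^2)^{-1}$ in Proposition 8. Partial fractions and Lemma 6(a), with $\eta=0$ and $\eta=s-1$, give $\operatorname{av}(B)\to s/(s+1)$. So all but $O(1/s)+o(1)$ of the mass of each eigenfunction lies in $|P-E|\lesssim s\kappa h$, with implied constants independent of $\kappa$.

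In case (I), a diagonal argument therefore gives a function $\kappa(h)\to0$ for which (a) and (b) hold with probability tending to one. For this choice, each eigenfunction is $o(1)$-close to an $o(h)$-quasimode of $P$.

### Proof of Theorem 2

Let $\mathcal O_n$ be the set of $\varphi\in\mathcal C^s$ with the following property. For some $\lambda_*>n$, every normalized real eigenfunction with $\lambda\in[\lambda_*/n,\lambda_*]$ has local law at distance less than $1/n$ from $\mathfrak B_1$.

*The set $\mathcal O_n$ is open.* Keep $\lambda_*$ fixed. Suppose $\varphi_k\to\varphi$ and each $\varphi_k$ has an eigenfunction violating the condition. By Schauder estimates, a subsequence of these converges in $C^2$ to an eigenfunction for $\varphi$ that also violates it.

*The set $\mathcal O_n$ is dense.* Let $\varphi$ be smooth and $n\ge2$. Apply Theorem 1 in case (II) to the metric $g'=e^\varphi g$, with $[E_1,E_2]=[n^{-2},1]$ and $[\kappa_1,\kappa_2]=[n^{-4},1]$. (The volume normalization only rescales $h$.) Put $\delta_0=\sqrt{h\log(1/h)}$ and
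$$\varphi_h=\varphi+\log(1-\delta_0V).$$
W.o.p., $\|\varphi_h-\varphi\|_{C^s}\prec h^{1/2-s}$, which tends to zero.

Since $d=2$, an eigenfunction of $e^{\varphi_h}g$ with $E=h^2\lambda^2\in[n^{-2},1]$ solves
$$(-h^2\Delta_{g'}+E\delta_0V)\psi=E\psi .$$
Theorem 1 is simultaneous in the coupling, so it applies to all these eigenfunctions.

The normalizations and sampling densities in the two theorems differ by factors $1+o(1)$. The local coordinates differ by maps that converge smoothly, and uniformly in $x$, to $y\mapsto y/\sqrt E$. Hence $\varphi_h\in\mathcal O_n$ w.o.p., with $\lambda_*=1/h$.

The intersection $\bigcap_{n\ge2}\mathcal O_n$ is therefore residual. For $\varphi$ in it, the min–max principle shows that the eigenvalue counting function is $\asymp\lambda^2$. So $[\lambda_*/n,\lambda_*]$ contains a proportion $1-O(n^{-2})$ of the frequencies up to $\lambda_*$. The union of these finite blocks over $n$ is the required subsequence. ∎
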